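\documentclass[a4paper,12pt]{amsproc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand\Z{{\mathbb Z}}
\newcommand\F{{\mathbb F}}
\newcommand\U{{\mathbb U}}
\newcommand\E{{\mathbb E}}
\newcommand\e{{\mathrm e}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Hadamard matrices of orders $8n$, $4p$ and $4q^2$]{Hadamard matrices of almost all orders $8n$, and of orders $4p$ and $4q^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Hadamard matrix of order $8n$ exists for all $n$ outside a set of density zero. Thus the Hadamard conjecture is true for at least half of the multiples of four. The proof rests on a multiplication theorem in which a large Hadamard divisor replaces the large power of $2$ of the classical asymptotic results. Combining it with a construction of Miyamoto, we also obtain Hadamard matrices of order $4p$ for almost all primes $p\equiv1\pmod 8$, and regular Hadamard matrices of order $4q^2$ for almost all primes $q$, the class $q\equiv 7\pmod 8$ included.
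\end{abstract}

\maketitle

\section{Introduction}

A square $(1,-1)$ matrix with pairwise orthogonal rows is a {\it Hadamard matrix}. It is {\it regular} if all its row sums are equal. We call $v$ a {\it Hadamard order} if there is a Hadamard matrix of order $v$, and we write $H_v$ for such a matrix. Every Hadamard order greater than $2$ is divisible by $4$, and the Hadamard conjecture asserts the converse. Paley's constructions \cite{Pa} give $\gg x/\log x$ orders up to $x$. De Launey and Gordon \cite{dLG} showed that products improve this by a factor $\exp(c(\log\log\log x)^2)$, and that the other constructions then known do no better. The asymptotic theorems of Seberry \cite{Se} and Craigen \cite{Cr1} give all orders $2^tn$ with $t$ at least a constant multiple of $\log n$. Recently $t$ has been reduced to $o(\log n)$; see Young \cite[Section~3]{Yo}, who draws on work of Mark and of Kolpakov. All of these results cover sets of density zero. Leung, Momihara and Xiang \cite{LMX} record the question of whether the Hadamard orders have positive density, and \cite{EKLO} surveys the present state of the subject.

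The hardest orders are those divisible by only a small power of $2$, because product constructions accumulate factors of $2$. The following theorem collects the results on such orders that are closest to this paper.

\begin{theorem}\label{thm:known}
Let $q$ be a prime power. Each of the following is a Hadamard order:
\begin{itemize}
\item[(1)] {\em \cite{XL91,XL96}} $4q^2$, if $q\equiv1\pmod 4$ or $q\equiv3\pmod 8$. The matrix may be taken regular {\em \cite{XXS}}.
\item[(2)] {\em \cite{LMS}} $4q^2$, if $q\equiv7\pmod{16}$ is a prime and a Jacobi sum of order $16$ satisfies one of certain linear relations.
\item[(3)] {\em \cite{LM,LMX}} $4(2q^2+1)$, if $q\equiv1\pmod4$ or $q=12c^2+4c+3$ with $c\in\Z$.
\item[(4)] {\em \cite{Mi}} $4q$, if $q\equiv1\pmod4$ and $q-1$ is a Hadamard order.
\end{itemize}
\end{theorem}

We say that a property holds for {\it almost all} members of a set of positive integers if the exceptions have relative natural density zero in that set. We prove the following two theorems.

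\begin{theorem}\label{thm:8n}
For almost all positive integers $n$ there exists a Hadamard matrix of order $8n$.
\end{theorem}

So the Hadamard orders have lower density at least $1/8$, where the conjectured density is $1/4$.

\begin{theorem}\label{thm:primes}
\begin{itemize}
\item[(1)] For almost all primes $p\equiv1\pmod8$ there exists a Hadamard matrix of order $4p$.
\item[(2)] For almost all primes $q$ there exists a regular Hadamard matrix of order $4q^2$, and hence a symmetric $(4q^2,2q^2-q,q^2-q)$ design.
\end{itemize}
\end{theorem}

We know of no earlier result giving the order $4p$ for a positive proportion of the primes $p$, or the order $4q^2$ for a positive proportion of the primes $q\equiv7\pmod8$. Both theorems are deduced from the following multiplication theorem, which costs a single factor of $2$.

\begin{theorem}\label{thm:mult}
For each $0<\eps<1$ there is a set $\mathcal E_\eps$ of positive integers, with $O_{\eps,A}(x/(\log x)^A)$ elements up to $x$ for every $A>0$, that has the following property. Let $\ell$ be $1$ or a prime congruent to $3$ modulo $8$. Let $k\ge180\ell^2$ be odd and suppose that $4k$ is a Hadamard order. Let $n\equiv1\pmod4$ be sufficiently large in terms of $\eps$ and $k$, with $n\notin\mathcal E_\eps$. Then $2k\ell nb$ is a Hadamard order for every Hadamard order $b\ge n^\eps$.
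\end{theorem}

Our matrices are obtained from a sparse weighing matrix by multiplying it on both sides by Hadamard matrices. This combines Craigen's method of weaving \cite{Cr2} with Agaian's way of saving a factor of $2$ in a product \cite{Ag}. The weighing matrix is a direct sum. Most summands come from Golay type recursions \cite{Go}, much as in \cite{Cr1}, and their orders are divisible by a large power of $2$. The main new step is to construct one summand whose order is four times an odd number, and to fit an odd number of copies of it among the others. For this we first solve the fitting problem with signed multiplicities and then remove the negative terms, an idea that goes back to Wilson \cite{Wi}.

\section{The construction}

We begin with notation. Let $i=\sqrt{-1}$ and $\U=\{\pm1,\pm i\}$. For a matrix $A$ of Laurent polynomials in $z$ over $\Z[i]$, let $A^*$ be its conjugate transpose with $z$ replaced by $z^{-1}$. We say that $A$ has {\it weight} $w$ if $A$ is square and $AA^*=wI$. In that case $A^*A=wI$ as well. A {\it complex Hadamard matrix} is a matrix over $\U$ whose weight equals its order. Let $\mathcal C$ be the set of orders congruent to $2$ modulo $4$ of complex Hadamard matrices.

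For an odd prime power $s$, the Paley conference matrix $C$ has order $s+1$, weight $s$, zero diagonal and all other entries $\pm1$. If $s\equiv1\pmod4$, then $C$ is symmetric and $C+iI$ shows that $s+1\in\mathcal C$.

An {\it $(\alpha,\beta)$-weave} of weight $w$ is a matrix over $\U\cup\{0\}$ of weight $w$, with its rows partitioned into classes of size $\alpha$ and its columns into classes of size $\beta$, such that each row class meets each column class in exactly one nonzero entry. Every row and column has $w$ nonzero entries. Hence there are $\alpha w$ column classes and $\beta w$ row classes, and the order is $\alpha\beta w$.

\begin{lemma}\label{lem:weave}
\begin{itemize}
\item[(1)] For fixed $w$ and $\alpha$, the set of $\beta$ for which an $(\alpha,\beta)$-weave of weight $w$ exists is closed under addition. The same holds with the roles of $\alpha$ and $\beta$ exchanged.
\item[(2)] If an $(\alpha,\beta)$-weave of weight $w$ exists, and $2\alpha$ and $2\beta$ are Hadamard orders, then $2\alpha\beta w$ is a Hadamard order.
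\end{itemize}
\end{lemma}
\begin{proof}
(1) Take the direct sum of two weaves and merge the $\alpha w$ column classes of one with those of the other, in pairs. For the second statement, transpose.

(2) List the rows and columns class by class. Replace each entry $u$ by the real $2\times2$ matrix of multiplication by $(1+i)u$. This gives a real matrix $X$ of weight $2w$. Each $2\alpha\times2\beta$ block of $X$ is zero apart from one $2\times2$ Hadamard submatrix $B$. Since $(\pm1,\pm1)B(\pm1,\pm1)^\top=\pm2$, the matrix $\frac12(I\otimes H_{2\alpha})X(I\otimes H_{2\beta})$ has entries $\pm1$. Its order and its weight are both $2\alpha\beta w$.
\end{proof}

Next we construct matrices whose order is a power of $2$. Let $A$ and $B$ be square matrices whose index sets are coloured by $\Z_2$. Put
\[
A\star B=\begin{pmatrix}A\otimes I&I\otimes B\\-I\otimes B^*&A^*\otimes I\end{pmatrix},
\]
and in both halves give the index $(u,v)$ the sum of the colours of $u$ and $v$. If $A$ and $B$ have weights $w$ and $w'$, then $A\star B$ has weight $w+w'$.

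Let $S$ be a finite subset of $\frac12\Z$. A {\it Golay matrix on $S$} is a matrix $M=\sum_{x\in S}M_xz^x$ of weight $2|S|$, with index set coloured by $\Z_2$, such that each $M_x$, partitioned by colour, is a $2\times2$ array of signed permutation matrices. For example, $H_2\otimes I$ is a Golay matrix on $\{0\}$. Multiplication by a power of $z$ translates $S$, and direct sums increase the order. Let $M$ and $N$ be Golay matrices on $S$ and $S'$. The following facts are immediate from the definitions.
\begin{itemize}
\item[(G1)] Suppose that $M$ and $N$ have the same order and that the $2|S||S'|$ sums in $S+\{0,c\}+S'$ are distinct. Then $M\,\mathrm{diag}(I,z^cI)\,N$ is a Golay matrix on this set.
\item[(G2)] If $S=-S$ and $S'=-S'$ are disjoint, then $M\star N$ is a Golay matrix on $S\cup S'$.
\end{itemize}
Let $f(\lambda)$ be the least $t$ such that there is a Golay matrix of order $2^t$ on $\{0,\ldots,\lambda-1\}$.

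\begin{lemma}\label{lem:golay}
We have $2^{f(\lambda)}\le2\lambda^2$ for all $\lambda\ge1$, and $f(\lambda)=o(\log\lambda)$ as $\lambda\to\infty$.
\end{lemma}
\begin{proof}
Applying (G1) to $M(z)$ and $N(z^{2\lambda})$ with $c=\lambda$, we get
\begin{equation}\label{eq:fprod}
f(2\lambda\lambda')\le\max\{f(\lambda),f(\lambda')\}.
\end{equation}
Let $\delta\in\{0,1\}$. A progression with difference $1$, centre $0$ and $2(\lambda_1+\cdots+\lambda_r)+\delta$ terms splits into sets $S_h\cup-S_h$, together with $\{0\}$ if $\delta=1$, where $S_h$ consists of $\lambda_h$ consecutive positive terms. By (G1) with $N=H_2\otimes I$, there is a Golay matrix of order $2^{f(\lambda_h)}$ on $S_h\cup-S_h$. Hence (G2) gives
\begin{equation}\label{eq:fsum}
f\big(2(\lambda_1+\cdots+\lambda_r)+\delta\big)\le1+\sum_{h=1}^r\big(f(\lambda_h)+1\big).
\end{equation}
As $f(1)=1$, the case $r=1$ proves the first claim by induction.

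Fix $j\ge3$, and write a large $\lambda$ as $2^ju+2\lambda_0+\delta$ with $1\le\lambda_0\le2^{j-1}$. Balog and S\'ark\"ozy \cite{BS} proved that every large $u$ is a sum of three positive integers $u_1,u_2,u_3$ with no prime factor above $\exp(3\sqrt{\log u\log\log u})$. This bound is less than $\lambda^{1/j}$. Collecting prime factors greedily, we write each $u_h$ as a product of $j$ positive integers not exceeding $\lambda^{2/j}$. Then $f(2^{j-1}u_h)\le1+(4/j)\log_2\lambda$ by \eqref{eq:fprod}, and so $f(\lambda)\le(12/j)\log_2\lambda+O_j(1)$ by \eqref{eq:fsum}. Since $j$ is arbitrary, the second claim follows.
\end{proof}

The next lemma is a variant of a standard product formula for complete complementary codes (compare \cite{SH}). The point is that $g$ need not be divisible by the $m_h$.

\begin{lemma}\label{lem:ccc}
Let $g,m_1,\ldots,m_j\in\mathcal C$ with $g\ge m_h^3$ for all $h$, and put $\lambda=m_1\cdots m_j$. Then there is a $g\times g$ matrix $P$ of weight $g\lambda$ in which every entry has the form $\sum_{x=0}^{\lambda-1}c_xz^x$ with all $c_x\in\U$.
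\end{lemma}
\begin{proof}
Say that $R=\sum_{x=0}^{m-1}R_xz^x$ is of {\it type $m$} if it has weight $m$ and each row of each $R_x$ has exactly one nonzero entry, which lies in $\U$. Let $m=m_h$. A complex Hadamard matrix of order $m$, multiplied on the right by $\mathrm{diag}(1,z,\ldots,z^{m-1})$, is of type $m$. So is $M(z^2)\,\mathrm{diag}(I,zI)$, where $M$ is a Golay matrix on $\{0,\ldots,m/2-1\}$ of order $2^t\le m^2$. Since $\gcd(m,2^t)=2$ and $g\ge2^tm$ is even, some direct sum $R^{(h)}$ of copies of these two matrices has order $g$. The product
\[
R^{(1)}(z)\,R^{(2)}(z^{m_1})\cdots R^{(j)}(z^{m_1\cdots m_{j-1}})
\]
is of type $\lambda$. Multiply it on the right by a complex Hadamard matrix of order $g$.
\end{proof}

We now describe the pieces from which weaves will be assembled. Let $G$ be $\Z$ or a quotient of $\Z$, and read exponents of $z$ in $G$. The elements of $G\times\Z_2$ are {\it points}, and the sets $\{x\}\times\Z_2$ are {\it cells}. An {\it interval} is a possibly empty union of consecutive cells, and its {\it length} is the number of these cells. We write $[x,y]=\{x,\ldots,y\}\times\Z_2$. A set has {\it complexity at most $K$} if it is a union of at most $K$ intervals and at most $K$ points. For $c\in G$, define
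\[
\rho_c(x,e)=(c-x,e+1).
\]

A {\it tile} of weight $w$ over $G$ is a matrix of weight $w$, with columns coloured by $\Z_2$ and all nonzero coefficients in $\U$, that satisfies the following condition: for each row and each point $(x,e)$, at most one column of colour $e$ has a term in $z^x$ in that row. The points for which there is such a column form the {\it block} of the row. Every block has $w$ points. A tile is {\it mirrored} if its rows can be split into pairs so that the two blocks of each pair are interchanged by some $\rho_c$.

We shall use integers of the form
\begin{equation}\label{eq:rep}
n=s+4gm_1\cdots m_j,\qquad s\equiv1\ (\mathrm{mod}\ 4)\text{ prime},\quad g,m_h\in\mathcal C,\quad g\ge m_h^3.
\end{equation}

\begin{proposition}\label{prop:tile}
Let $n$ be as in \eqref{eq:rep}, and let $\ell$ be $1$ or a prime congruent to $3$ modulo $8$. Then there is a mirrored tile over $\Z$ of weight $\ell n$ whose order $D$ satisfies $D\equiv4\pmod8$ and $D\le\ell(s+1)g$. Its blocks have complexity at most $4\ell$ and lie in $[-6\ell n,6\ell n]$.
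\end{proposition}
\begin{proof}
Let $\chi$ be the quadratic character of $\F_s$. Consider the functions $\phi$ on $\F_s^2\setminus\{0\}$ with $\phi(av)=\chi(a)\phi(v)$ for $a\in\F_s^*$, and use as coordinates their values on representatives of the $s+1$ projective points. The Paley matrix $C$ acts by $(C\phi)(u)=\sum_v\chi(\det(u,v))\phi(v)$, where $v$ runs over the representatives. For a nonsquare $a$, put $\theta(v_1,v_2)=(av_2,v_1)$ and $J\phi=\phi\circ\theta$. Then $J$ is a signed permutation matrix. Since $\theta^2=a$ and $\chi(\det\theta)=-1$, we have $J^2=-I$ and $CJ=-JC$. Hence the matrices $E_\pm=I\pm iJ$ are Hermitian and satisfy
\[
E_\pm^2=2E_\pm,\qquad E_+E_-=E_-E_+=0,\qquad CE_\pm=E_\mp C.
\]
Let $P$ be given by Lemma~\ref{lem:ccc}, and put $m=gm_1\cdots m_j$ and $Q=z^{g+s}P(z^g)$. Define
\[
T=C\otimes I+E_+\otimes Q-E_-\otimes Q^*.
\]
Its order is $(s+1)g\equiv4\pmod8$, and
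\[
TT^*=sI+2m(E_++E_-)\otimes I+(CE_+-E_-C)\otimes Q^*+(E_+C-CE_-)\otimes Q=nI.
\]

Put $s_0=(s-1)/2$. Label the indices of $C$ as $(y,e)$ with $0\le y\le s_0$ and $e\in\Z_2$, in such a way that $J$ interchanges $(y,0)$ and $(y,1)$ up to sign. The indices of $T$ are then $(y,e,u)$ with $0\le u<g$. Give column $(y,e,u)$ the colour $e$ and multiply it by $z^{y+u}$. The three terms of $T$ now contribute to row $(y,e,u)$ the points of
\[
[u,u+s_0]\setminus\{(u+y,e)\},\qquad[y+g+s,\,y+g+s+m-1],\qquad[y-s-m,\,y-s-1],
\]
each exactly once. These sets are disjoint and lie in $[-2n+1,2n-1]$. So $T$ is a tile whose blocks have complexity at most $4$. With $c=g-1+s_0$, the map $\rho_c$ interchanges the blocks of the rows $(y,e,u)$ and $(s_0-y,e+1,g-1-u)$. This settles the case $\ell=1$.

If $\ell>1$, take the direct sum of $(\ell+1)/4$ copies of $T$; this number is odd. Divide its rows into sets of size $\ell+1$, each a union of mirror pairs. In each set, multiply the two rows of the $h$th pair by $z^{4nh}$ and $z^{-4nh}$, where $1\le h\le(\ell+1)/2$. The blocks in one set are now disjoint, and $\rho_c$ still interchanges them in pairs. Multiply each set of rows on the left by a conference matrix of order $\ell+1$. The result has weight $\ell n$, and each new block is the union of all but one of the blocks in a set. Two new blocks that omit the two members of a pair are interchanged by $\rho_c$. The stated bounds follow.
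\end{proof}

The following two theorems are proved in Sections~\ref{sec:absorb} and~\ref{sec:rep}. The first turns such a tile into weaves, and the second shows that the representation \eqref{eq:rep} is nearly always available.

\begin{theorem}\label{thm:absorb}
Let $K\ge6$, let $k$ and $w$ be odd with $w\ge k\ge5K^2$, and put $t=4+2\max_{\lambda\le w}f(\lambda)$. Suppose that there is a mirrored tile over $\Z_{kw}$ of weight $w$ and order $D\equiv4\pmod8$ whose blocks have complexity at most $K$. Then a $(2k,\beta)$-weave of weight $w$ exists for every even $\beta\ge5k^34^tD$.
\end{theorem}

\begin{theorem}\label{thm:rep}
Let $\eps,A>0$. All but $O_{\eps,A}(x/(\log x)^A)$ of the positive integers $n\le x$ with $n\equiv1\pmod4$ have a representation \eqref{eq:rep} with $(s+1)g\le n^\eps$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Let $\mathcal E_\eps$ be the exceptional set of Theorem~\ref{thm:rep} for the exponent $\eps/2$. Put $w=\ell n$ and $K=6\ell$. Since $k>12$, the tile of Proposition~\ref{prop:tile} remains a tile when its exponents are reduced modulo $kw$. By Lemma~\ref{lem:golay}, $5k^34^tD\le n^{\eps/2+o(1)}\le b/2$ for large $n$, and $b/2$ is even. So Theorem~\ref{thm:absorb} gives a $(2k,b/2)$-weave of weight $w$. Now apply Lemma~\ref{lem:weave}(2).
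\end{proof}

\section{Proof of Theorem~\ref{thm:absorb}}\label{sec:absorb}

Write $w=2w_0+1$, $G=\Z_{kw}$ and $\Omega=G\times\Z_2$. In this section a {\it block} is any $w$-subset of $\Omega$, and a {\it partition} is a partition of $\Omega$ into $2k$ blocks. Let $[S]$ be the class of the block $S$ under translation by $G$. We compute in the free abelian group on these classes. For a tile $T$ or a partition $\Pi$, we write $[T]$ or $[\Pi]$ for the sum of the classes of its blocks. The first two lemmas also hold for $k=1$.

\begin{lemma}\label{lem:develop}
If $T$ is a tile of weight $w$ and $[T]=[\Pi_1]+\cdots+[\Pi_r]$ for some partitions $\Pi_h$, then there is a $(2k,kr)$-weave of weight $w$.
\end{lemma}
\begin{proof}
After multiplying rows by powers of $z$, we may divide the rows of $T$ into sets $R_1,\ldots,R_r$ so that the blocks of $R_h$ form $\Pi_h$. Define $X$ by letting its entry in row $(u,x)$ and column $(v,y)$, for $x,y\in G$, be the coefficient of $z^{y-x}$ in $T_{uv}$. Then $X$ has weight $w$. Take the sets $R_h\times\{x\}$ as row classes. For each point $(y,e)$, take the columns $(v,y)$ with $v$ of colour $e$ as a column class. These two classes meet in exactly one nonzero entry, because $(y-x,e)$ lies in exactly one block of $\Pi_h$. There are $rkw$ row classes and each column has $w$ nonzero entries, so every column class has size $kr$.
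\end{proof}

A {\it punctured interval} is an interval of odd length with one point of its middle cell removed. In particular, a single point is a punctured interval. A block is {\it simple} if it is the disjoint union of a punctured interval and an interval. A partition is {\it simple} if all its blocks are. Let $\Gamma$ be the group of order $4$ generated by $(x,e)\mapsto(-x,e)$ and $(x,e)\mapsto(x,e+1)$.

\begin{lemma}\label{lem:absorber}
For each simple block $S$ there is a tile $T_S$ of weight $w$ and order $2^t$ with $[T_S]=2^{t-2}\sum_{\gamma\in\Gamma}[\gamma S]$.
\end{lemma}
\begin{proof}
Translate $S$ so that $S=E\cup F$, where $E$ is $[-j,j]$ with a point of the cell $0$ removed and $F$ is an interval. If $j=0$, let $A=(1)$. Otherwise let $A=(1)\star M$, where $M$ is a Golay matrix of order $2^{f(j)}$ on $\{\pm1,\ldots,\pm j\}$, which exists by (G1). Every row of $A$ and of $A^*$ has block $E$ or $\rho_0E$. If $F$ is empty, let $T=A$. Otherwise let $T=A\star N$, where $N$ is a Golay matrix of least $2$-power order on a set of consecutive integers representing the cells of $F$.

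Then $T$ is a tile of weight $w$ whose order divides $2^{t-2}$. Each of its blocks is the union of $E$ or $\rho_0E$ with $F$ or $\rho_0F$, and so lies in the $\Gamma$-orbit of $S$. The group $\Gamma$ acts on tiles by inverting $z$ and by exchanging the colours. Take the direct sum of the four images of $T$, repeated until the order is $2^t$.
\end{proof}

\begin{lemma}\label{lem:complete}
If $U\subset\Omega$ has size $w$ or $2w$ and complexity at most $K$, then $\Omega\setminus U$ is a disjoint union of simple blocks.
\end{lemma}
\begin{proof}
The set $\Omega\setminus U$ consists of at most $2K$ maximal intervals, which we call gaps, and at most $K$ further points, which we call loose. At most $w+K\le2w$ cells meet $U$. So some gap, which we call the long gap, has length at least $(k-2)w/(2K)\ge(2K+1)w$.

Treat each of the other gaps as follows. Cut off as many intervals of length $w_0$ as possible and set them aside. If a nonempty remainder is left, make its length $y$ congruent to $w_0$ modulo $2$, by splitting an end cell into two loose points if necessary. Then take $w_0-y+1$ cells from one end of the long gap, and declare one point of their middle cell loose. The resulting punctured interval and the remainder form a simple block.

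After this there are $u\le7K$ loose points, and the long gap still has length at least $w$. The number of points of $\Omega\setminus U$ not yet in a block is $hw$, where $2k-2-2K\le h\le2k$. Thus $u\le h$. Also $u\equiv h\pmod2$, because $w$ is odd and the other unused points form whole cells. Split $(h-u)/2\le w$ cells at the end of the long gap into loose points. There remain $h$ loose points and $hw_0$ whole cells. Hence the length of the long gap is now a multiple of $w_0$, and the remaining cells form $h$ intervals of length $w_0$. Attach one loose point to each.
\end{proof}

For a block $S$, put $\langle S\rangle=[S]+[\rho_0S]$. Note that $[\rho_cS]=[\rho_0S]$ for all $c$.

\begin{lemma}\label{lem:relation}
If $S$ is a simple block, then $k\langle S\rangle$ is a sum of at most $9k$ terms $\pm[\Pi]$ with $\Pi$ a simple partition.
\end{lemma}
\begin{proof}
Write $S=E\cup F$ with $E$ a punctured interval and $F$ an interval. Let $S^\circ$ be obtained by moving $F$ so that it lies immediately to the right of $E$. We first show that $\langle S\rangle-\langle S^\circ\rangle$ is a sum of at most four terms of the required kind. We may assume that $F$ is not empty.

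Suppose that $S\cap\rho_cS=\emptyset$, and put $S'=E\cup\rho_cF$. Then $S'$ is a simple block and $S'\cup\rho_cS'=S\cup\rho_cS$. This set has complexity at most $6$. Partitioning its complement by Lemma~\ref{lem:complete}, we obtain simple partitions $\Pi,\Pi'$ with
\[
\langle S\rangle-\langle S'\rangle=[\Pi]-[\Pi'].
\]
Let $X\subset G$ be the projection of $S$. The condition $S\cap\rho_cS=\emptyset$ holds unless $c\in X+X$. As $X$ is a union of two runs of at most $w$ consecutive residues, $|X+X|\le6w$. The map $c\mapsto\rho_cF$ is a bijection onto the $kw$ translates of $F$. So $F$ can be moved in this way to all but at most $6w$ of its translates. The same is true for $S^\circ$. Since $k>12$, both $S$ and $S^\circ$ can be moved to the same block $S'$, and the claim follows.

The block $S^\circ$ is an interval of length $w_0+1$ with one point missing. Let $S_1$ be the simple block formed by this point and the $w_0$ cells following the interval. Then $S^\circ\cup S_1$ is an interval of length $w$. Translating by the multiples of $w$, we obtain a simple partition $\Pi_1$ with
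\[
k\langle S^\circ\rangle+k\langle S_1\rangle=[\Pi_1]+[\rho_0\Pi_1].
\]
The block $S_1^\circ$ is a translate of $\{(0,e)\}\cup[1,w_0]$, and this set fills $[-w_0,w_0]$ together with its image under $\rho_0$. So $k\langle S_1^\circ\rangle=[\Pi_2]$ for a simple partition $\Pi_2$. Therefore
\[
k\langle S\rangle=k\big(\langle S\rangle-\langle S^\circ\rangle\big)+[\Pi_1]+[\rho_0\Pi_1]-k\big(\langle S_1\rangle-\langle S_1^\circ\rangle\big)-[\Pi_2],
\]
which gives at most $8k+3\le9k$ terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absorb}]
Let $T$ be the given tile. Since $T$ is mirrored, $[T]$ is a sum of $D/2$ terms $\langle S\rangle$. By Lemma~\ref{lem:complete}, each such $S$ lies in a partition $\Pi_S$ whose other blocks are simple, and
\[
\langle S\rangle=[\Pi_S]+[\rho_0\Pi_S]-\sum_{S'\in\Pi_S,\ S'\ne S}\langle S'\rangle.
\]
Lemma~\ref{lem:relation} now gives
\[
k[T]=\sum_{\Pi\in\mathcal P}[\Pi]-\sum_{\Pi\in\mathcal N}[\Pi],
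\]
where $\mathcal P$ is a list of partitions and $\mathcal N$ is a list of at most $9k^2D$ simple partitions. Let $T'$ be the direct sum of $k$ copies of $T$ and of one tile $T_S$ for each block $S$ of each $\Pi\in\mathcal N$. By Lemma~\ref{lem:absorber},
\[
[T']=\sum_{\Pi\in\mathcal P}[\Pi]+\sum_{\Pi\in\mathcal N}\Big(2^{t-2}\sum_{\gamma\in\Gamma}[\gamma\Pi]-[\Pi]\Big),
\]
and here all the negative terms cancel. Counting rows, we see that $[T']$ is a sum of $r=D/2+2^t|\mathcal N|$ partitions. By Lemma~\ref{lem:develop} there is a $(2k,\beta_1)$-weave with $\beta_1=kr$. Note that $\beta_1\equiv2\pmod4$ and $\beta_1\le10k^32^tD$.

Next work over $\Z_w$, and let $S=\{(0,0)\}\cup[1,w_0]$. Its four images under $\Gamma$ form two partitions. Lemmas~\ref{lem:absorber} and~\ref{lem:develop}, with $1$ in place of $k$, give a $(2,\beta_2)$-weave with $\beta_2=2^{t-1}$. By Lemma~\ref{lem:weave}(1) there is a $(2k,\beta_2)$-weave.

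Since $\gcd(\beta_1,\beta_2)=2$, every even $\beta\ge\beta_1\beta_2$ is a nonnegative integer combination of $\beta_1$ and $\beta_2$. Another application of Lemma~\ref{lem:weave}(1) completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:rep}}\label{sec:rep}

This is a Goldbach type problem with one small prime, and we treat it by the circle method. Write $\e(\xi)=\exp(2\pi i\xi)$, and let $\|\xi\|$ be the distance from $\xi$ to $\Z$. We use the Siegel--Walfisz theorem, the mean value theorem for Dirichlet polynomials and Vinogradov's estimate \cite[Corollary~5.29, Theorems~9.1 and~13.6]{IK}. We also need two results on primes $r$ in short intervals. In both, $B\ge2$ is fixed and $N$ is large.
\begin{itemize}
\item[(P1)] (See \cite{PPS}.) If $q\le(\log N)^B$ and $\gcd(a,q)=1$, then
\[
\sum_{N<r\le N+N^{2/3},\ r\equiv a\,(q)}\log r=\frac{N^{2/3}}{\varphi(q)}+O_B\Big(\frac{N^{2/3}}{(\log N)^B}\Big).
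\]
\item[(P2)] (Matom\"aki and Shao \cite[Theorem~1.3]{MS}.) Let $\alpha_1,\ldots,\alpha_d$ be real. If
\[
\Big|\sum_{N<m\le N+N^{4/5}}\Lambda(m)\,\e\Big(\sum_{h=1}^d\alpha_h(m-N)^h\Big)\Big|\ge\frac{N^{4/5}}{(\log N)^B},
\]
then some positive integer $q'\le(\log N)^{O_d(B)}$ satisfies $\|q'\alpha_h\|\le(\log N)^{O_d(B)}N^{-4h/5}$ for $1\le h\le d$.
\end{itemize}

It is enough to count the exceptions in $(x,2x]$ for large $x$. Fix $j\ge2$ with $5/(j+4)<\eps$, and put
\[
L=\log x,\qquad Y=\lfloor x^{1/(j+4)}\rfloor,\qquad\mathcal I=(3^{-j-2}Y,\,Y].
\]
Implied constants may depend on $j$ and on the exponents $A,B,B'$ below. Choose primes $r_0\in(Y^4,2Y^4]$ and $r_1,\ldots,r_{j-1}\in(Y,2Y]$, all congruent to $1$ modulo $4$, independently and uniformly at random. Put
\[
Z=4(r_0+1)(r_1+1)\cdots(r_{j-1}+1).
\]
Then $Z\asymp x/Y$, and the real interval $Z\mathcal I$ contains all $y$ with $x/2\le y\le2x$. Define
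\[
\nu(m)=\sum_{r\equiv1\,(4),\ r+1\in\mathcal I}\frac{2\log r}{r+1}\Pr\big(Z(r+1)=m\big),\qquad
R(n)=\sum_{s\le Y}(\log s)\,\nu(n-s),
\]
where $r$ and $s$ run over primes. Suppose that $n\in(x,2x]$, $n\equiv1\pmod4$ and $R(n)>0$. Then $n$ has a representation \eqref{eq:rep} with $g=r_0+1$ and $(s+1)g\ll Y^5$, so that $(s+1)g\le n^\eps$. Hence we must show that $R(n)$ is rarely zero.

By the prime number theorem and the usual mean square bound for divisor functions, there is a constant $c$, depending only on $j$, such that
\begin{equation}\label{eq:l2}
\sum_m\Pr(Z=m)^2\ll L^cY/x,\qquad\sum_m\nu(m)^2\ll L^c/x.
\end{equation}
Let $\mathcal R_q$ be the set of the $\varphi(4q)/2$ reduced residues $a$ modulo $4q$ with $a\equiv1\pmod4$.

\begin{lemma}\label{lem:mellin}
Let $B>0$. For $q\le L^B$, $a\in\mathcal R_q$ and real $\tau$ with $|\tau|\le x$, we have
\[
\Delta_a(\tau):=\sum_{r\equiv a\,(4q),\ r+1\in\mathcal I}(\log r)(r+1)^{i\tau-1}-\frac1{\varphi(4q)}\int_{\mathcal I}v^{i\tau-1}\,dv\ll L^{-B}.
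\]
\end{lemma}
\begin{proof}
If $|\tau|\le Y^{1/4}$, cut the range into intervals $(N,N+N^{2/3}]$ and a negligible remainder. On each of them $v^{i\tau-1}$ is constant up to a relative error $O(Y^{-1/12})$, and the claim follows from (P1).

Let $|\tau|>Y^{1/4}$. The integral is $O(Y^{-1/4})$. Cut the sum into intervals $(N,N+N^{4/5}]$ and detect the congruence by the characters $\e(br/4q)$. It is then enough to show that on each interval the sum of $(\log r)(r+1)^{i\tau}\e(br/4q)$ is $O(N^{4/5}L^{-B})$. Up to a constant and an error $O(1/Y)$, we may replace $\frac\tau{2\pi}\log(r+1)$ by $\sum_{h=1}^d\alpha_h(r-N)^h$, where
\[
d=5(j+5),\qquad\alpha_h=\frac{(-1)^{h-1}\tau}{2\pi h(N+1)^h}.
\]
Let $h\ge1$ be least with $|\tau|\le Y^{h-1/4}$. Then $h\le d$ and $|\alpha_h|\ll Y^{-1/4}$. Moreover $|\alpha_h|\gg Y^{-3/4}$ if $h=1$, and $|\alpha_h|\gg Y^{-5/4}$ if $h\ge2$. So every positive $q'\le L^{O(1)}$ satisfies
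\[
\|4qq'\alpha_h\|\ge|\alpha_h|\gg Y^{1/20}N^{-4h/5}.
\]
The left side is unchanged when $b/4q$ is added to $\alpha_1$. Thus the conclusion of (P2) fails, and therefore so does its hypothesis. Proper prime powers contribute a negligible amount, and the required bound follows.
\end{proof}

\begin{lemma}\label{lem:short}
Let $B>0$, $q\le L^B$ and $b\in\Z$. Put $\theta=\E\,\e(bZ(a+1)/q)$, where $a$ is uniform in $\mathcal R_q$ and independent of $Z$. Then
\[
\sum_{x<n\le2x}\Big|\sum_{n-Y\le m<n}\nu(m)\e(bm/q)-\frac{\theta Y}n\Big|^2\ll\frac{Y^2}{xL^B}.
\]
\end{lemma}
\begin{proof}
With $\delta_m$ the unit mass at $m$, consider the complex measure
\[
\kappa=\sum_m\nu(m)\e(bm/q)\,\delta_m-\E\big[\e(bZ(a+1)/q)\,1_{Z\mathcal I}(y)\big]\frac{dy}y.
\]
It is supported on $y\asymp x$, and its second term equals $\theta\,dy/y$ for $x/2\le y\le2x$. We have
\[
\widehat\kappa(\tau):=\int y^{i\tau}d\kappa(y)=2\sum_{a\in\mathcal R_q}F_a(\tau)\Delta_a(\tau),\qquad
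F_a(\tau)=\sum_m\Pr(Z=m)\,\e\Big(\frac{bm(a+1)}q\Big)m^{i\tau}.
\]
The mean value theorem and \eqref{eq:l2} give $\int_{-T}^T|F_a|^2\ll(1+TY/x)L^c$. Let $\eta\asymp Y/x$. Summing over dyadic ranges, we find that $\int|F_a(\tau)|^2\min(\eta^2,\tau^{-2})\,d\tau\ll\eta^2L^c$, and that the range $|\tau|>x$ contributes only $O(\eta^2L^c/Y)$. Now $\Delta_a(\tau)\ll1$ for all $\tau$, and Lemma~\ref{lem:mellin} gives $\Delta_a(\tau)\ll L^{-B'}$ for $|\tau|\le x$ and any $B'\ge B$. For $B'$ large, Plancherel's theorem in the variable $\log y$ yields
\[
V(\eta):=\int_0^\infty\big|\kappa\big((y,y\exp\eta]\big)\big|^2\frac{dy}y\ll\int|\widehat\kappa(\tau)|^2\min(\eta^2,\tau^{-2})\,d\tau\ll\eta^2L^{-B}.
\]

We pass to intervals of fixed length as Saffari and Vaughan do in \cite{SV}. Write $(y,y+Y]$ as the difference of $(y,y+u]$ and $(y+Y,y+u]$, and average over $2Y\le u\le3Y$. Then
\[
\int\big|\kappa\big((y,y+Y]\big)\big|^2dy\le\frac2Y\int_Y^{3Y}\!\!\int\big|\kappa\big((y,y+u]\big)\big|^2dy\,du\ll x\sup_{\eta\asymp Y/x}V(\eta)\ll\frac{Y^2}{xL^B},
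\]
where the second step substitutes $y+u=y\exp\eta$. Finally, for $n-1<y<n$, the expression inside the absolute value in the lemma equals $\kappa((y-Y,y])+O(Y^2/x^2)$.
\end{proof}

Let $c_q$ denote the Ramanujan sum and let $Q=L^B$. We use Heath-Brown's approximation \cite{HB} to the primes,
\[
\Lambda_Q(h)=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}c_q(h).
\]

\begin{lemma}\label{lem:model}
Uniformly for real $\xi$,
\[
\sum_{s\le Y}(\log s)\e(\xi s)-\sum_{1\le h\le Y}\Lambda_Q(h)\e(\xi h)\ll YL^4Q^{-1/2}.
\]
\end{lemma}
\begin{proof}
Choose a reduced fraction $b/q$ with $q\le Y/Q^4$ and $|\xi-b/q|\le Q^4/(qY)$. Expand the Ramanujan sums in $\Lambda_Q$. Every other fraction with denominator at most $Q$ is at distance at least $1/(2qQ)\ge Q^3/(2Y)$ from $\xi$, so these fractions contribute $O(Y/Q^2)$ in total. If $q\le Q$, the remaining term is $\frac{\mu(q)}{\varphi(q)}\sum_{h\le Y}\e((\xi-b/q)h)$. By the Siegel--Walfisz theorem this equals the sum over primes up to $O(Y/Q)$. If $q>Q$, there is no remaining term, and Vinogradov's estimate bounds the sum over primes by $O\big((Yq^{-1/2}+Y^{4/5}+(Yq)^{1/2})L^4\big)$.
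\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
In $R(n)$, replace the primes $s$ by $\Lambda_Q$. The mean square error is bounded by Parseval's identity, Lemma~\ref{lem:model} and \eqref{eq:l2}. Then expand $\Lambda_Q$ and apply Lemma~\ref{lem:short}, with $3B$ in place of $B$, to each fraction. We obtain
\begin{equation}\label{eq:var}
\sum_{x<n\le2x}\Big|R(n)-\frac Yn\mathfrak S(n)\Big|^2\ll\frac{Y^2L^{c+8}}{xQ},\qquad
\mathfrak S(n)=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}\,\E\,c_q\big(n-Z(a+1)\big).
\end{equation}

Let $n$ be odd. For an odd prime $p$, let $\vartheta_p$ be the probability that $4\prod_{h=0}^j(a_h+1)=n$ in $\F_p$, where the $a_h$ are independent and uniform in $\F_p^*$. Put $\vartheta_2=0$ and $u_p=(1-p\vartheta_p)/(p-1)$. By the Siegel--Walfisz theorem and the Chinese remainder theorem,
\[
\mathfrak S(n)=\sum_{q\le Q}\mu(q)^2\prod_{p\mid q}u_p+O(1/Q).
\]
If $p\mid n$, then $\vartheta_p\ll1/p$ and $u_p\ll1/p$. If $p\nmid2n$, put $W=4\prod_{h=1}^j(a_h+1)$. Then $\vartheta_p=\Pr(W\notin\{0,n\})/(p-1)=1/p+O(1/p^2)$, and $u_p\ll1/p^2$. Moreover, for odd $p$ the product $(a_0+1)W$ takes both zero and nonzero values. So $1+u_p=p(1-\vartheta_p)/(p-1)$ is always positive, and for fixed $p$ it takes only finitely many values. It follows that
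\[
\prod_p(1+u_p)\gg(\varphi(n)/n)^{O(1)}\gg1/L.
\]
The terms with $q>Q$ in the expansion of this product have total absolute value at most
\[
Q^{-1/2}\prod_p(1+p^{1/2}|u_p|)\ll Q^{-1/2}d(n),
\]
where $d(n)$ is the number of divisors of $n$. We have $d(n)\le L^{A+1}$ for all but $O(x/L^A)$ integers $n\le2x$. If $B>2A+4$, then $\mathfrak S(n)\gg1/L$ for all the other odd $n\in(x,2x]$. By \eqref{eq:var}, at most $O(xL^{c+10}/Q)$ of these have $R(n)=0$. Taking also $B\ge A+c+10$ proves the theorem.
\end{proof}

\section{Proofs of Theorems~\ref{thm:8n} and~\ref{thm:primes}}

To apply Theorem~\ref{thm:mult} to a typical integer, we need many primes $p$ for which $4p$ is a Hadamard order. We obtain them from Theorem~\ref{thm:mult} itself, by means of Miyamoto's theorem \cite{Mi}. We include a proof of the latter because we also need regularity.

\begin{lemma}\label{lem:miyamoto}
Let $v\equiv1\pmod4$ be a prime power such that $v-1$ is a Hadamard order. Then there is a Hadamard matrix of order $4v$. If $v=q^2$ with $q\equiv3\pmod4$, then there is a regular one.
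\end{lemma}
\begin{proof}
Index the Paley matrix $C$ by $\F_v\cup\{\infty\}$, so that $C_{xy}=\chi(x-y)$ and $C_{x\infty}=C_{\infty x}=1$ for $x,y\in\F_v$. The matrix
\[
X=C\oplus C\oplus\begin{pmatrix}I&H_{v-1}\\-H_{v-1}^\top&I\end{pmatrix}
\]
has order $4v$ and weight $v$. Denote the indices of the two copies of $C$ by $x_1,x_2$ ($x\in\F_v\cup\{\infty\}$), and those of the two halves of the last summand by $x_1',x_2'$ ($x\in\F_v^*$). Take the pairs $\{x_h,x_h'\}$ as both row and column classes. Add the row classes $\{0_1,0_2\}$ and $\{\infty_1,\infty_2\}$, and the column classes $\{0_1,\infty_2\}$ and $\{\infty_1,0_2\}$. Then $X$ is a real $(2,2)$-weave. After listing rows and columns class by class, $H=(I\otimes H_2)X(I\otimes H_2)$ is a Hadamard matrix, where we take $H_2$ symmetric.

Now let $v=q^2$ with $q\equiv3\pmod4$. On the nonzero elements of a one-dimensional $\F_q$-subspace $S$ of $\F_v$, the character $\chi$ takes a constant value $\chi_S$. Each sign occurs for $(q+1)/2$ subspaces. A coset of $S$ other than $S$ meets every other such subspace in one nonzero point. Hence
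\[
\sum_{y\in S}\chi(x-y)=\chi_S\,(q1_S(x)-1)\qquad(x\in\F_v).
\]
Let $\xi_1$ be $1$ at $\infty$ and on $(q+1)/2$ additive cosets of $\F_q$, and $-1$ elsewhere. Then $C\xi_1=q\xi_1$. As $(q+1)/2$ is even, we can choose signs $\sigma_S$ with $\sum\sigma_S=\sum\sigma_S\chi_S=0$. Put $\xi_2=\sum\sigma_S1_S$. Then $C\xi_2=q\sum\sigma_S\chi_S1_S$. Both $\xi_2$ and $C\xi_2/q$ vanish at $0$ and $\infty$ and are $\pm1$ elsewhere.

Thus $\xi=(\xi_1,\xi_2,0)$ has exactly one nonzero entry in each column class, $X\xi/q$ has exactly one in each row class, and these entries are $\pm1$. So $H$ maps the $(1,-1)$ vector $(I\otimes H_2)\xi$ to $2q$ times the $(1,-1)$ vector $(I\otimes H_2)X\xi/q$. Negating suitable rows and columns of $H$ makes all row sums equal to $2q$.
\end{proof}

Again put $L=\log x$. Call an integer $N\le2x$ {\it $\eps$-exceptional} if it has a divisor $n\in\mathcal E_\eps$ with $n\ge x^{1/2}$. Summing $2x/n$ over these $n$ shows that, for every $A$, there are $O_{\eps,A}(x/L^A)$ such $N$.

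\begin{lemma}\label{lem:sieve}
Let $\mathcal A$ be either the set of all integers in $(x,2x]$, or the set of numbers $p-1\in(x,2x]$ with $p$ prime in a fixed reduced class modulo a fixed integer $m$. Let $\mathcal D$ be a set of primes up to $x^{1/5}$, not dividing $m$ in the second case, and put $\sigma=\sum_{d\in\mathcal D}1/d$. Then the proportion of members of $\mathcal A$ with a prime factor in $\mathcal D$ is at least $\sigma/(1+\sigma)-O_A(L^{-A})$, for every $A$.
\end{lemma}
\begin{proof}
Let $\omega(N)$ be the number of $d\in\mathcal D$ dividing $N$. Put $\sigma'=\sigma$ in the first case and $\sigma'=\sum1/(d-1)$ in the second. Up to errors $O_A(L^{-A})$, the mean of $\omega$ over $\mathcal A$ is $\sigma'$, and the mean of $\omega^2$ is at most $\sigma'^2+\sigma'$. In the second case this follows from the Bombieri--Vinogradov theorem \cite[Theorem~17.1]{IK}, since the moduli involved are at most $mx^{2/5}$. Now average the inequality $1_{\omega>0}\ge2\omega/(1+\sigma')-\omega^2/(1+\sigma')^2$.
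\end{proof}

Call a prime $p\equiv1\pmod8$ {\it good} if $p-1$ is a Hadamard order. By Lemma~\ref{lem:miyamoto}, $4p$ is then a Hadamard order too.

\begin{proposition}\label{prop:good}
For large $x$, there are $\gg x/\log x$ good primes $p$ with $x<p-1\le2x$.
\end{proposition}
\begin{proof}
Let $k=197$. This is a prime, and $4k=787+1$ is a Paley order. Let $\mathcal A(x)$ be the set of numbers $p-1\in(x,2x]$ with $p$ prime and $p\equiv1+8k\pmod{32k}$, so that $|\mathcal A(x)|\asymp x/L$. Let $\delta(x)$ be the proportion of Hadamard orders in $\mathcal A(x)$. We show that $\delta(x)$ is bounded away from zero.

For $0<\eps<1/10$, let $\delta^*$ be the infimum of $\delta$ on $[x^\eps,x^{1/5}]$. Let $\mathcal D$ be the set of good primes in this range, and put $\sigma=\sum_{d\in\mathcal D}1/d$. Summation over dyadic intervals gives $\sigma\gg\delta^*\log(1/(10\eps))$ for large $x$, with an absolute implied constant. Fix $\eps$ so small that $\sigma\ge4\delta^*$ for all large $x$.

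Call an integer $d\in[x^\eps,x^{1/5}]$ {\it useful} if $d\equiv1\pmod4$, $k\nmid d$, and $4d$ is a Hadamard order. If $N\in\mathcal A(x)$ has a useful divisor $d$, then $N=8kdn$ with $n\equiv1\pmod4$ and $x^{1/2}\le n\le x$. Unless $N$ is $\eps$-exceptional, Theorem~\ref{thm:mult} with $\ell=1$ and $b=4d$ shows that $N$ is a Hadamard order. We apply this observation twice.

First, the numbers $d=(r+1)/4\in[x^\eps,x^{1/5}]$ with $r\equiv3\pmod{16k}$ prime are useful, by Paley's construction. Their reciprocal sum is $\gg1$. Let $\omega(N)$ count those that divide $N$. The Bombieri--Vinogradov theorem gives $\sum_{N\in\mathcal A(x)}\omega(N)\gg x/L$. The mean square bound for the divisor function gives $\sum_{N\le2x}\omega(N)^2\ll xL^3$. By the Cauchy--Schwarz inequality, $\gg x/L^5$ members of $\mathcal A(x)$ have a useful divisor. Hence $\delta(x)\gg L^{-4}$ for large $x$.

Second, the members of $\mathcal D$ are useful, and the first step shows that $\sigma\ge4\delta^*\gg L^{-4}$. By Lemma~\ref{lem:sieve}, for all $x$ beyond some $x_0$,
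\[
\delta(x)\ge\frac\sigma{1+\sigma}-O(L^{-5})\ge\frac\sigma{2(1+\sigma)}\ge\min\{1/4,\delta^*\}.
\]
Take $x_0$ large enough that, by the first step, $\delta\ge\delta_0$ on $[x_0^\eps,x_0]$ for some $0<\delta_0\le1/4$. The last inequality extends this bound to $[x_0,x_0^5]$, then to $[x_0^5,x_0^{25}]$, and so on.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:8n} and~\ref{thm:primes}]
Let $\mathcal A$ be one of three subsets of $(x,2x]$: all integers, the numbers $p-1$ with $p\equiv1\pmod8$ prime, or the numbers $q-1$ with $q\equiv3\pmod4$ prime. Let $\eta>0$. By Dirichlet's theorem and Proposition~\ref{prop:good}, we can choose $y_1$, then $y_2$, then $\eps$, so that for large $x$ each of the following sets has reciprocal sum greater than $1/\eta$:
\begin{itemize}
\item the primes congruent to $3$ modulo $8$ up to $y_1$;
\item the good primes in $[180y_1^2,y_2]$;
\item the good primes in $[x^\eps,x^{1/5}]$.
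\end{itemize}
By Lemma~\ref{lem:sieve}, all but a proportion $3\eta+o(1)$ of the $N\in\mathcal A$ have prime factors $\ell_0$, $k$ and $d$ in these three sets respectively. Discarding a further proportion $o(1)$, we may assume that $N$ is not $\eps$-exceptional and is not divisible by a power of $2$ exceeding $x^{1/5}$. For one of the two choices $\ell\in\{1,\ell_0\}$ we then have
\[
N=2^a\,k\ell dn,\qquad n\equiv dn\equiv1\pmod4,\qquad x^{1/2}\le n\le x,
\]
and neither $n$ nor $dn$ lies in $\mathcal E_\eps$.

Theorem~\ref{thm:mult} with $b=4d$ shows that $8k\ell dn$ is a Hadamard order. By doubling, so is $8N$, and so is $N$ itself if $8\mid N$. As $\eta$ is arbitrary, the first choice of $\mathcal A$ proves Theorem~\ref{thm:8n}. The second choice shows that almost all primes $p\equiv1\pmod8$ are good, which proves Theorem~\ref{thm:primes}(1).

For the third choice we have $q-1=2k\ell dn$. Apply Theorem~\ref{thm:mult} to $dn$ with the Paley order $b=q+1$. It shows that $q^2-1$ is a Hadamard order, and Lemma~\ref{lem:miyamoto} gives a regular Hadamard matrix of order $4q^2$. The primes $q\equiv1\pmod4$ are covered by Theorem~\ref{thm:known}(1). This proves Theorem~\ref{thm:primes}(2).
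\end{proof}

Our results are asymptotic, and they settle no particular small order. They also leave open most of the orders congruent to $4$ modulo $8$, since those in Theorem~\ref{thm:primes} form a set of density zero. The factor $8$ in Theorem~\ref{thm:8n} comes from Lemma~\ref{lem:weave}(2), which combines two Hadamard matrices of orders divisible by $4$. Removing the last factor of $2$ would prove the Hadamard conjecture for almost all multiples of $4$. We do not know whether $4n$ is a Hadamard order even for a positive proportion of the odd integers $n$.

\begin{thebibliography}{99}

\bibitem{Ag}
S. S. Agaian, {\it Hadamard Matrices and Their Applications}, Lecture Notes in Mathematics {\bf 1168}, Springer, Berlin, 1985.

\bibitem{BS}
A. Balog, A. S\'ark\"ozy, On sums of integers having small prime factors I, {\it Studia Sci. Math. Hungar.} {\bf 19} (1984), 35--47.

\bibitem{Cr1}
R. Craigen, Signed groups, sequences, and the asymptotic existence of Hadamard matrices, {\it J. Combin. Theory, Ser. A} {\bf 71} (1995), 241--254.

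\bibitem{Cr2}
R. Craigen, Constructing weighing matrices by the method of weaving, {\it J. Combin. Des.} {\bf 3} (1995), 1--13.

\bibitem{dLG}
W. de Launey, D. M. Gordon, On the density of the set of known Hadamard orders, {\it Cryptogr. Commun.} {\bf 2} (2010), 233--246.

\bibitem{EKLO}
R. Egan, I. S. Kotsireas, S. London, P. \'O Cath\'ain, Recent progress in the construction of Hadamard matrices, {\tt arXiv:2610.27175}.

\bibitem{Go}
M. J. E. Golay, Complementary series, {\it IRE Trans. Inform. Theory} {\bf 7} (1961), 82--87.

\bibitem{HB}
D. R. Heath-Brown, The ternary Goldbach problem, {\it Rev. Mat. Iberoamericana} {\bf 1} (1985), 45--59.

\bibitem{IK}
H. Iwaniec, E. Kowalski, {\it Analytic Number Theory}, Amer. Math. Soc., Providence, 2004.

\bibitem{LMS}
K. H. Leung, S. L. Ma, B. Schmidt, New Hadamard matrices of order $4p^2$ obtained from Jacobi sums of order $16$, {\it J. Combin. Theory, Ser. A} {\bf 113} (2006), 822--838.

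\bibitem{LM}
K. H. Leung, K. Momihara, New constructions of Hadamard matrices, {\tt arXiv:1809.05253}.

\bibitem{LMX}
K. H. Leung, K. Momihara, Q. Xiang, A new family of Hadamard matrices of order $4(2q^2+1)$, {\tt arXiv:1907.02623}.

\bibitem{MS}
K. Matom\"aki, X. Shao, Discorrelation between primes in short intervals and polynomial phases, {\it Int. Math. Res. Not.} (2021), 12330--12355; {\tt arXiv:1902.04708}.

\bibitem{Mi}
M. Miyamoto, A construction of Hadamard matrices, {\it J. Combin. Theory, Ser. A} {\bf 57} (1991), 86--108.

\bibitem{Pa}
R. E. A. C. Paley, On orthogonal matrices, {\it J. Math. Phys.} {\bf 12} (1933), 311--320.

\bibitem{PPS}
A. Perelli, J. Pintz, S. Salerno, Bombieri's theorem in short intervals, {\it Ann. Scuola Norm. Sup. Pisa Cl. Sci.} {\bf 11} (1984), 529--539.

\bibitem{SV}
B. Saffari, R. C. Vaughan, On the fractional parts of $x/n$ and related sequences II, {\it Ann. Inst. Fourier} {\bf 27} (1977), 1--30.

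\bibitem{Se}
J. Seberry Wallis, On the existence of Hadamard matrices, {\it J. Combin. Theory, Ser. A} {\bf 21} (1976), 188--195.

\bibitem{SH}
N. Suehiro, M. Hatori, $N$-shift cross-orthogonal sequences, {\it IEEE Trans. Inform. Theory} {\bf 34} (1988), 143--146.

\bibitem{Wi}
R. M. Wilson, The necessary conditions for $t$-designs are sufficient for something, {\it Utilitas Math.} {\bf 4} (1973), 207--215.

\bibitem{XL91}
M.-Y. Xia, G. Liu, An infinite class of supplementary difference sets and Williamson matrices, {\it J. Combin. Theory, Ser. A} {\bf 58} (1991), 310--317.

\bibitem{XL96}
M.-Y. Xia, G. Liu, A new family of supplementary difference sets and Hadamard matrices, {\it J. Statist. Plann. Inference} {\bf 51} (1996), 283--291.

\bibitem{XXS}
T. Xia, M.-Y. Xia, J. Seberry, Regular Hadamard matrix, maximum excess and SBIBD, {\it Australas. J. Combin.} {\bf 27} (2003), 263--275.

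\bibitem{Yo}
C. Young, An asymptotic form of the Hadamard conjecture, {\tt arXiv:2612.12372}.

\end{thebibliography}
\end{document}
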